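# Beyond Tree-like Stabbing Planes: Lower Bounds for Narrow R(CP) with Arbitrary Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stabbing Planes is the tree-like fragment of Krajíček's proof system R(CP), whose lines are disjunctions of integer linear inequalities. We prove that every dag-like R(CP) refutation of the bit pigeonhole principle with $n$ holes, using at most $n^{1/400}$ inequalities per line, has $n^{\Omega(\log n/\log\log n)}$ lines. There is no restriction on coefficients, depth or regularity. To our knowledge, no superpolynomial bound of this kind was known even for two inequalities per line.

The result follows from a lower bound on dag-like communication protocols whose nodes are Boolean combinations of real comparisons. This gives the first superpolynomial lower bounds for dags over intersections of triangles, sought by Garg, Göös, Kamath and Sokolov, and for protocols with equality, the main problem posed by Folwarczný. The proof is an elementary recursive adversary argument.

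## 1 Introduction

Beame et al. [BFI+18] introduced the *Stabbing Planes* (SP) proof system as a model of branch-and-cut algorithms. An SP refutation is a tree that repeatedly splits a polytope along an integer inequality until every piece is empty. Such trees are now known to require exponential size [GP24].

A tree cannot reuse its work. A solver that learns from conflicts can: it may notice that a few branching decisions made a subproblem infeasible, and record that they cannot all hold. This reasoning is formalized by Krajíček's system R(CP) [Kra98], whose lines are disjunctions of inequalities. Beame et al. showed that SP is equivalent to tree-like R(CP). The *width* of a line is its number of inequalities, that is, the number of decisions it records.

Width one is essentially Cutting Planes, where exponential lower bounds hold for arbitrary coefficients [Pud97]. For larger width, the known dag-like bounds for CNF formulas require small coefficients [Kra98]. The difficulty appears at width two, since two inequalities with large coefficients can encode a whole system of linear equations.

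We remove the restriction on coefficients, up to polynomial width. Let $\mathrm{BPHP}^p_n$ be the bit pigeonhole principle with $p$ pigeons and $n$ holes. For $p=n+1$ it has $O(n^3)$ clauses.

**Theorem 1.1.** *Let $n$ be a power of $4$ and $n<p\le 2^{n^{1/400}}$. Every R(CP) refutation of $\mathrm{BPHP}^p_n$ of width at most $n^{1/400}$ has $n^{\Omega(\log n/\log\log n)}$ lines, whatever its coefficients.*

We do not settle the case of unrestricted width, and our bound is quasipolynomial rather than exponential.

### R(CP) in Communication Complexity

Split the name of each hole between two players. A refutation then becomes a dag-like protocol for the *collision problem* $\mathrm{Coll}^p_m$, where $m=\sqrt n$. Each node of the protocol is determined by $k$ comparisons $\alpha(x)>\beta(y)$, where $k$ is the width. We call this a *$k$-comparison dag*. The functions $\alpha$ and $\beta$ may be arbitrary.

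**Theorem 1.2.** *Let $m$ be large, $p>m^2$, and $k,\log p\le m^{1/200}$. If $m\le S\le 2^{m^{1/200}}$, then every $k$-comparison dag for $\mathrm{Coll}^p_m$ with at most $S$ nodes has depth $m^{\Omega(\log m/\log\log S)}$. In particular, every $k$-comparison dag for $\mathrm{Coll}^p_m$ has $m^{\Omega(\log m/\log\log m)}$ nodes.*

Some bound on $k$ is necessary, because about $N$ comparisons per node suffice to solve every monotone Karchmer–Wigderson game on $N$ variables in linear size [Fol22].

Theorem 1.2 also covers lines that choose their comparisons adaptively.

**Theorem 1.3.** *Consider refutations of $\mathrm{BPHP}^{n+1}_n$ by sound rules with at most two premises, in which every line has an $r$-round real communication protocol for the split above. If $r=\mathrm{polylog}(n)$, they have $n^{\Omega(\log n/\log\log n)}$ lines. If $r=n^{o(1)}$, they have $n^{\omega(1)}$ lines.*

The usual adversary keeps a large rectangle inside the current node. A node such as $\{\alpha(x)=\beta(y)\}$ may contain only tiny rectangles, so our adversary must avoid such nodes. It relies on two ideas.

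First, shrinking one side of a rectangle is almost free. Suppose that Alice shrinks her set, and some value becomes much more likely for her than for Bob. Then Bob can cheaply discard his inputs that have this value.

Second, the adversary uses this freedom to choose Alice's set so that no moderate further shrinking helps more than a small fraction of the nodes. This fraction is measured with weights, which grow when a node is helped. Each node is therefore helped only $O(\log S/\log b)$ times in $b$ stages. If each stage costs $\Lambda$ bits of density, the last stage ends inside a rectangle that costs $O(\Lambda\log S/\log b)$ bits rather than $b\Lambda$. The adversary forgets everything else. Each level of recursion thus multiplies the number of steps by $b$, and the cost by at most $\log S$.

### 1.1 Related Work

**Lower bounds for R(CP).** Krajíček [Kra98] proved a lower bound of the form $2^{n^{\Omega(1)}}/c^{w\log^2 n}$ for width $w$ and coefficients of magnitude $c$. It is trivial for exponentially large coefficients. For tree-like proofs, Kojevnikov [Koj07] removed the dependence on $c$, and Gläser and Pfetsch [GP24] removed both restrictions. Hirsch and Sluch [HS26] prove dag-like lower bounds when the axioms $0\le z_i\le 1$ are not all available. They record that with these axioms no superpolynomial bound is known for unrestricted R(CP).

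**Dag-like protocols.** Exponential bounds for one comparison per node come from monotone real circuits [Pud97, HC99] and from lifting [GGKS20]. Hrubeš and Pudlák [HP17] proved one for the bit pigeonhole principle, using the split that we use. Garg et al. [GGKS20] asked about intersections of two or more triangles, that is, conjunctions of comparisons. Folwarczný [Fol22] showed that conjunctions of any constant number $k\geq2$ of comparisons are polynomially equivalent to protocols with equality, and asked for a superpolynomial lower bound.

Protocols with equality simulate resolution over parities. For that system Braun [Bra26] recently proved an exponential bound. His argument uses polynomials over $\mathbb F_2$ and is specific to linear equations.

**Techniques.** The decomposition of a comparison by its first differing bit is used in [Fol22]. Our spread and light sets adapt density restoration [GLM+16, GPW17], and deleting exceptional rows and columns follows [HC99, GGKS20]. The choice of Alice's set is in the spirit of correlation rounding [BRS11]. The weights follow the multiplicative weights method [LW94], and the recursion on time recalls Savitch's theorem [Sav70].

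### 1.2 Organization

Section 2 gives the definitions. Section 3 describes the adversary's positions and a single step, and Section 4 proves Theorem 1.2. Section 5 derives the consequences.

## 2 Preliminaries

Logarithms are to base 2. The *density* of $A'\subseteq A$ is $|A'|/|A|$.

**Resolution over Cutting Planes.** A CNF formula is encoded by the inequalities $0\le z_i\le1$ and one inequality per clause. A line of an R(CP) proof is a disjunction of integer linear inequalities. It is an input inequality, an axiom $(az\ge c)\vee(az\le c-1)$, or the conclusion of one of the rules listed in [BFI+18]. A refutation ends with the empty disjunction. We use only that every rule has at most two premises and is sound on $0/1$ assignments.

**Bit Pigeonhole Principle.** Let $m$ be a power of two, $n=m^2$ and $p>n$. Each pigeon $i\in[p]$ has $2\log m$ variables, which name a hole $(x_i,y_i)\in[m]^2$. For every two pigeons and every hole, $\mathrm{BPHP}^p_n$ has a clause saying that they are not both in that hole.

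**Collision Problem.** Alice has a *row* $x\in[m]^p$ and Bob has a *column* $y\in[m]^p$. A pair $\{i,i'\}$ of distinct pigeons *collides* in $x$ if $x_i=x_{i'}$, and likewise for $y$. The problem $\mathrm{Coll}^p_m$ is to find a pair that collides in both.

**Real Communication.** A *comparison* is a predicate $\alpha(x)>\beta(y)$, where $\alpha$ and $\beta$ are real-valued functions. An $r$-round real communication protocol is a decision tree of depth $r$ whose queries are comparisons.

**Comparison Dags.** A *$k$-comparison dag* for $\mathrm{Coll}^p_m$ is a directed acyclic graph with one source and out-degree at most two. Each node $v$ has a set $N_v\subseteq[m]^p\times[m]^p$, in which membership is determined by the outcomes of $k$ comparisons associated with $v$. We require the following.

- The set of the source contains every input.
- If $v$ is not a sink, then $N_v$ is contained in the union of the sets of its children.
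- Each sink $v$ has a pair that collides in both $x$ and $y$ for every $(x,y)\in N_v$.

The *depth* is the length of the longest path.

**Proposition 2.1.** *An R(CP) refutation of $\mathrm{BPHP}^p_n$ with $S$ lines and width $k$ yields a $k$-comparison dag for $\mathrm{Coll}^p_m$ with at most $S$ nodes.*

*Proof.* Take as nodes the lines on which the last line depends. Let the children of a line be its premises, and let $N_v$ be the set of inputs that falsify $v$. The failure of an inequality is a comparison: move Alice's terms to one side and Bob's to the other. Soundness gives the covering condition. A clause of the formula fails only if its two pigeons collide in both $x$ and $y$. All other initial lines have $N_v=\emptyset$. ∎

**Cells.** Only the relative order of the values in a comparison matters. Replace each value of $\alpha$ by twice its rank among all values of $\alpha$ and $\beta$, and each value of $\beta$ by twice its rank plus one. We may thus assume that all values are binary strings of length $L=\lceil p\log m\rceil+2$, ordered lexicographically, and that $\alpha(x)\ne\beta(y)$ always.

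Let $v$ have comparisons $(\alpha_j,\beta_j)_{j\in[k]}$. A *name of $v$* is a pair $\nu=(v,\ell)$ with $\ell\in[L]^k$. Define two $k$-tuples of strings:

- the $j$th entry of $g_\nu(x)$ is the first $\ell_j$ bits of $\alpha_j(x)$;
- the $j$th entry of $h_\nu(y)$ is the first $\ell_j$ bits of $\beta_j(y)$, with the last of them flipped.

The *cell* $(\nu,c)$ of $v$ is the rectangle $g_\nu^{-1}(c)\times h_\nu^{-1}(c)$. On it, $\alpha_j(x)$ and $\beta_j(y)$ first differ in position $\ell_j$, and the outcome of the comparison is determined by $c$. Hence **every cell of $v$ that meets $N_v$ is contained in $N_v$.**

## 3 An Adversary for the Collision Problem

Throughout Sections 3 and 4, fix a dag as in Theorem 1.2 and put
$$b=\lceil m^{1/200}\rceil .$$
Thus $k,\log p,\log S\le b$. Numerical inequalities are asserted for sufficiently large $m$. In particular, $\log(L+1)\le 2b-2$.

### 3.1 Cores and Positions

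Let $A\subseteq[m]^p$ be nonempty. Its *core* is the set of pairs that collide in every member of $A$. These pairs form a partition of $[p]$ into cliques. Let $\mathrm{rk}(A)$ be $p$ minus the number of cliques, counting singletons. Then
$$|\mathrm{core}(A)|\le \mathrm{rk}(A)^2\qquad\text{and}\qquad |A|\le m^{p-\mathrm{rk}(A)}.$$
Passing to a nonempty subset can only enlarge the core, and a strictly larger core has strictly larger rank.

We use two measures of deficiency:
$$d(A)=\log\frac{m^p}{|A|}-\frac{\mathrm{rk}(A)}2\log m,\qquad d'(A)=\log\frac{m^p}{|A|}-\frac{\mathrm{rk}(A)}4\log m .$$
The bound on $|A|$ gives
$$\mathrm{rk}(A)\le d(A)\le d'(A)\le\tfrac32 d(A). \tag{1}$$
Passing to a subset of density $2^{-t}$ increases each of $d$ and $d'$ by at most $t$.

Call $A$

- *spread* if $d(A')\ge d(A)-1$ for every nonempty $A'\subseteq A$;
- *light* if every pair outside its core collides in at most an $m^{-1/4}$ fraction of its members;
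- *controlled* if $d(A)\le b^{14}$.

A controlled set has at most $b^{28}$ pairs in its core, and
$$b^{28}m^{-1/4}\le 1/32. \tag{2}$$

**Lemma 3.1.**

1. *Every spread set is light.*
2. *Every nonempty set $C$ has a nonempty light subset $C'$ with $d'(C')\le d'(C)$.*
3. *If $A$ is spread and a nonempty $A'\subseteq A$ has $d'(A')\le d'(A)+t$, then $A'$ has density at least $2^{-2t-1}$.*
4. *If $A$ is light, $B$ is controlled, and their cores are disjoint, then some pair of $\mathrm{core}(B)$ collides in at most $1/32$ of the members of $A$.*

*Proof.* For item 1, let $A'$ consist of the members of $A$ in which a given pair outside the core collides. If $A'$ is nonempty then $\mathrm{rk}(A')\ge\mathrm{rk}(A)+1$. Spreadness gives $\log(|A|/|A'|)\ge\frac12\log m-1\ge\frac14\log m$.

For item 2, choose a nonempty $C'\subseteq C$ minimizing $d'$, and argue in the same way.

For item 3, put $z=\log(|A|/|A'|)$ and $r=(\mathrm{rk}(A')-\mathrm{rk}(A))\log m$. We have $z-r/4\le t$ and $z-r/2\ge-1$. Twice the first inequality minus the second gives $z\le2t+1$.

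Item 4 follows from (2) by a union bound over $\mathrm{core}(B)$. ∎

**Positions.** A *position at $v$* is a nonempty rectangle $A\times B\subseteq N_v$ whose sides are light and have disjoint cores. It is *spread* if both sides are spread.

The set of all inputs is a spread position at the source, with $d=0$ on both sides. There is no position at a sink, because the sink's pair would belong to both cores.

### 3.2 A Single Step

**Lemma 3.2.** *Let $A\times B$ be a spread position at $v$ with $d(A),d(B)\le b^{14}/2$. Then $v$ has a child $v'$ and a position at $v'$ that lies in a cell of $v'$, and whose sides are subsets of $A$ and $B$ of density at least $2^{-b^4}$.*

*Proof.* We use the following *halving* operation. Suppose that we have a position $A_1\times B_1$ and subsets $A_2\subseteq A_1$, $B_2\subseteq B_1$ of density at least $1/2$.

- Delete from $A_2$ the rows in which a pair of $\mathrm{core}(B_1)$ collides. Pass to a light subset $A_3$ by Lemma 3.1(2).
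- Delete from $B_2$ the columns in which a pair of $\mathrm{core}(A_3)$ collides. Pass to a light subset $B_3$ in the same way.

By Lemma 3.1(4), each deletion leaves at least a quarter of $A_1$ or $B_1$, respectively. So $A_3\times B_3$ is a position, and $d'$ has grown by at most 2 on each side. We will perform at most $4b^2$ halvings, so by (1) all sets involved are controlled.

The node $v$ is not a sink. Process the at most $2k$ comparisons $(\alpha,\beta)$ of its children in turn. Let $\theta$ be a value of $\alpha$ that is a median on the current rows. One halving takes us inside either
$$\{\alpha\ge\theta\}\times\{\beta<\theta\}\qquad\text{or}\qquad\{\alpha\le\theta\}\times\{\beta>\theta\}.$$
Let $a(x)$ be the length of the longest common prefix of $\alpha(x)$ and $\theta$, and define $a'(y)$ likewise for $\beta(y)$. Make both constant, one binary digit at a time, using $\lceil\log(L+1)\rceil$ further halvings.

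We have $a\ne a'$, since otherwise $\alpha(x)$ and $\beta(y)$ would lie strictly on the same side of $\theta$. Put $\ell=\min(a,a')+1$. On the current rectangle, $\alpha$ and $\beta$ first differ in position $\ell$, and the first $\ell$ bits of each are constant.

After at most $2k\cdot2b\le4b^2$ halvings, the rectangle lies in a cell of each child. It meets $N_{v'}$ for some child $v'$, so it is contained in $N_{v'}$. On each side $d'$ has grown by at most $8b^2$. By Lemma 3.1(3), the densities are at least $2^{-16b^2-1}\ge2^{-b^4}$. ∎

## 4 Lower Bounds on Comparison Dags

Put
$$s=3b^2,\qquad D=\frac{\log(3S)}{\log b},\qquad I=\Big\lfloor\frac{\log b}{\log\log S}\Big\rfloor,\qquad \Lambda_i=b^4(\log S)^i .$$
Then $1\le I\le\log b$, and $\Lambda_i\le b^5$ for $i\le I$. Also $2D+1\le\log S$. The total number of names is at most
$$SL^k\le 2^s/32. \tag{3}$$

The following fact justifies the deletions that make one-sided shrinking cheap.

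**Fact 4.1.** *Suppose that for each name $\nu$ we have a function $\varphi_\nu$ on a finite set $A$ and a probability distribution $r_\nu$ on its possible values. Then at most $1/32$ of the elements $x\in A$ have a name $\nu$ with*
$$\Pr_{x'\in A}[\varphi_\nu(x')=\varphi_\nu(x)]<2^{-s}\,r_\nu(\varphi_\nu(x)).$$

*Proof.* For a fixed name, summing over the offending values bounds the fraction by $2^{-s}$. Now apply (3). ∎

Our main lemma lets the adversary take $b^i$ steps at a cost of $\Lambda_i$ bits.

**Lemma 4.2.** *Let $0\le i\le I$, and let $A_0\times B_0$ be a spread position at $v_0$ with $d(A_0),d(B_0)\le(I-i)b^{13}$. Then there is a path of length $b^i$ from $v_0$ to a node $v$, and a position at $v$ that lies in a cell of $v$, and whose sides are subsets of $A_0$ and $B_0$ of density at least $2^{-\Lambda_i}$.*

*Proof of Theorem 1.2, given Lemma 4.2.* Apply the lemma at the source with $i=I$. The depth is at least $b^I=m^{\Omega(\log m/\log\log S)}$. For the last assertion, either the dag has more than $m^{\log m}$ nodes, or we may take $S=m^{\log m}$. The number of nodes exceeds the depth. ∎

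The rest of this section proves Lemma 4.2 by induction on $i$. The case $i=0$ is Lemma 3.2. Let $i\ge1$ and put
$$\Lambda=\Lambda_{i-1},\qquad K=D\Lambda+4bs .$$
Since $\Lambda\ge b^4$, we have
$$2(K+s)+1\le(2D+1)\Lambda\le\Lambda_i\le b^5. \tag{4}$$

### 4.1 Preparing to Forget

We first set aside the rectangles that the adversary may return.

Call a cell $(\nu,c)$ *popular* if $g_\nu=c$ on at least a $2^{-K}$ fraction of $A_0$. Each name has at most $2^K$ popular cells.

For each popular cell, start with $C=A_0\cap g_\nu^{-1}(c)$. While $|C|\ge2^{-K-s}|A_0|$, remove from $C$ a light subset $C'$ with $d'(C')\le d'(C)$. Call the removed subsets the *row pieces* of the cell. Define its *column pieces* in the same way, starting from $B_0\cap h_\nu^{-1}(c)$ and using $|B_0|$ in the threshold.

A row piece $C'$ has $d'(C')\le d'(A_0)+K+s$. By Lemma 3.1(3) and (4), its density in $A_0$ is at least $2^{-\Lambda_i}$. In particular it is controlled. The same holds for column pieces.

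*Mark* every row and column that is left over for some popular cell. By (3), the marked fraction on each side is at most
$$SL^k\cdot2^K\cdot2^{-K-s}\le1/32 .$$

### 4.2 Truncation and Codes

Fix a node $v$ and its $j$th comparison. Call a binary string *rare* if it is a prefix of $\alpha_j(x)$ for fewer than $2^{-K}|A_0|$ rows $x\in A_0$. The *truncation* of a string is its shortest rare prefix, or the string itself if it is not rare. Truncate $k$-tuples entry by entry.

Let $f_v(x)$ be the truncation of $(\alpha_1(x),\dots,\alpha_k(x))$. For a name $\nu$ of $v$, let $\bar g_\nu(x)$ and $\bar h_\nu(y)$ be the truncations of $g_\nu(x)$ and $h_\nu(y)$. We need two properties.

- **$f_v$ determines $\bar g_\nu$.** Keep at most the first $\ell_j$ bits of the $j$th entry. For a value $z$ of $f_v$, write $z^\nu$ for the resulting value of $\bar g_\nu$.
- **$f_v$ has few values.** Each entry extends a string that is not rare by one bit, and at most $2^K$ strings of each length are not rare. So $f_v$ has at most $(2L\cdot2^K)^k\le2^{2b^6}$ values.

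A *code* $q$ assigns to each node $v$ a probability distribution $q_v$ that is positive on the range of $f_v$ and supported there. For a set $A$ of rows, a set $B$ of columns, and a name $\nu$ of $v$, write
$$A[\nu,c]=\Pr_{x\in A}[\bar g_\nu(x)=c],\qquad B[\nu,c]=\Pr_{y\in B}[\bar h_\nu(y)=c],\qquad q[\nu,c]=\Pr_{z\sim q_v}[z^\nu=c].$$

Each row $x$ carries its own weight $W_x(v)$ for every node $v$. All weights are initially 1. With respect to the current weights, define
$$\mathrm{cost}_q(x)=\frac{\sum_v W_x(v)\log\big(1/q_v(f_v(x))\big)}{\sum_v W_x(v)} .$$
Costs are nonnegative. Under the uniform code they are at most $2b^6$.

### 4.3 The Rounds

The adversary plays $b$ rounds. Round $t$ starts from a position $A_{t-1}\times B_{t-1}$ at a node $v_{t-1}$, with at most $1/32$ of each side marked.

1. **Bob shrinks.** Delete from $B_{t-1}$ the marked columns and those in which a pair of $\mathrm{core}(A_{t-1})$ collides. Let $B$ minimize $d$ among the nonempty subsets of what remains.

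2. **Alice shrinks.** Delete from $A_{t-1}$ the marked rows and those in which a pair of $\mathrm{core}(B)$ collides. Also delete each row $x$ for which some name $\nu$, with $c=\bar g_\nu(x)$, satisfies
$$A_{t-1}[\nu,c]<2^{-s}B[\nu,c].$$
Choose a nonempty subset $A$ of the remaining rows and a code $q$ so that
$$\Psi(A,q)=d(A)+b^5\max_{x\in A}\mathrm{cost}_q(x)$$
is within 1 of its infimum over all such choices.

3. **Bob discards.** Delete from $B$ each column $y$ for which some name $\nu$, with $c=\bar h_\nu(y)$, satisfies
$$B[\nu,c]<2^{-s}\max\{A[\nu,c],\,q[\nu,c]\}.$$
Call the remaining set $B'$.

4. **Recurse.** Apply the induction hypothesis to $A\times B'$. This gives a node $v_t$, reached in $b^{i-1}$ steps, and a position $A_t\times B_t$ in a cell of $v_t$. Its sides have density at least $2^{-\Lambda}$ in $A$ and $B'$.

5. **Reweight.** For $x\in A_t$, say that a node $v$ is *touched at $x$* if some name $\nu$ of $v$, with $c=\bar g_\nu(x)$, satisfies
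$$A_t[\nu,c]\ge2^{2s}q[\nu,c].$$
Mark $x$ if the touched nodes carry more than a $1/b^2$ fraction of its total weight. Then multiply $W_x(v)$ by $b$ for every node $v$ touched at $x$.

The next two claims, proved together by induction on $t$, show that every round can be carried out.

**Claim 4.3.** *The rectangle $A\times B'$ is a spread position at $v_{t-1}$. All of $A$, $B$, $B'$, $A_t$ and $B_t$ have deficiency $d$ at most $(I-i)b^{13}+3tb^{11}$.*

This bound is at most $(I-i+1)b^{13}$. So all these sets are controlled, and the induction hypothesis applies in step 4.

*Proof.* By Lemma 3.1(4), step 1 deletes at most $2/32$ of the columns. Hence $d(B)\le d(B_{t-1})+1$. The set $B$ is spread by minimality, and its core is disjoint from that of $A_{t-1}$.

By Lemma 3.1(4) and Fact 4.1, step 2 deletes at most $3/32$ of the rows. Comparing $(A,q)$ with the set of all remaining rows under the uniform code gives
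$$d(A)\le d(A_{t-1})+2b^{11}+2 .$$
Comparing it with $(A',q)$ for a nonempty $A'\subseteq A$ gives $d(A')\ge d(A)-1$, so $A$ is spread. The deletions ensure that the cores of $A$ and $B$ are disjoint.

By two applications of Fact 4.1, step 3 deletes at most $2/32$ of $B$. Since $B$ is light, $B'$ has the same core. Every nonempty $B''\subseteq B'$ satisfies $d(B'')\ge d(B)\ge d(B')-1$, so $B'$ is spread.

Finally, step 4 increases $d$ by at most $\Lambda\le b^5$ on each side. The total increase in the round is at most $3b^{11}$. ∎

**Claim 4.4.** *Step 5 marks at most $1/32$ of $A_t$.*

*Proof.* We show that otherwise step 2 had a much better choice. All costs refer to the weights at the start of the round. Define
$$q'_v(z)=\frac{q_v(z)}2+\frac1{2L^k}\sum_{\nu\text{ a name of }v}A_t[\nu,z^\nu]\,\frac{q_v(z)}{q[\nu,z^\nu]} .$$
For each name, the summand is a probability distribution in $z$. There are $L^k$ names of $v$, so $q'$ is a code.

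We always have $q'_v(z)\ge q_v(z)/2$. If $v$ is touched at $x$, then $L^k\le2^s$ gives
$$q'_v(f_v(x))\ge2^{s-1}q_v(f_v(x)).$$
Hence every row $x$ marked in step 5 satisfies
$$\mathrm{cost}_{q'}(x)\le\mathrm{cost}_q(x)+1-s/b^2=\mathrm{cost}_q(x)-2 .$$

Suppose that the set $M$ of these rows has density more than $1/32$ in $A_t$. Then its density in $A$ is at least $2^{-\Lambda-5}$, so
$$\Psi(M,q')\le\Psi(A,q)+\Lambda+5-2b^5<\Psi(A,q)-1 .$$
This contradicts the choice of $(A,q)$. ∎

### 4.4 The Last Cell Is Popular

After $b$ rounds we have followed a path of length $b^i$ to $v=v_b$. The position $A_b\times B_b$ lies in a cell $(\nu,c)$ of $v$, and this cell is contained in $N_v$.

**Claim 4.5.** *The cell $(\nu,c)$ is popular.*

*Proof.* Fix an unmarked row $x\in A_b$ and any column $y\in B_b$. Both survived every deletion, and $x$ was never marked.

In each round the total weight of $x$ grew by a factor of at most $1+1/b$. It therefore ends below $3S$. Each touch multiplies $W_x(v)$ by $b$, so $v$ was touched at $x$ in at most $D$ rounds.

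Let $\bar c$ be the truncation of $c$, so that $\bar g_\nu(x)=\bar h_\nu(y)=\bar c$. Put $P_t=A_t[\nu,\bar c]$. Then $P_b=1$.

Consider round $t$, with its sets $A,B$ and its code $q$. Since $y$ survived step 3 and $x$ survived step 2,
$$\max\{A[\nu,\bar c],\,q[\nu,\bar c]\}\le2^sB[\nu,\bar c]\le2^{2s}P_{t-1}. \tag{5}$$
If $v$ was not touched at $x$ in this round, then (5) gives
$$P_t<2^{2s}q[\nu,\bar c]\le2^{4s}P_{t-1}.$$
In every round, $A_t$ has density at least $2^{-\Lambda}$ in $A$, so (5) also gives
$$P_t\le2^{\Lambda}A[\nu,\bar c]\le2^{\Lambda+2s}P_{t-1}.$$
Multiplying over the $b$ rounds yields $1=P_b\le2^{D\Lambda+4bs}P_0$. That is, $P_0\ge2^{-K}$.

If $\bar g_\nu(x')=\bar c$, then the $j$th entry of $\bar c$ is a prefix of $\alpha_j(x')$ for every $j$. So $P_0\ge2^{-K}$ implies that no entry of $\bar c$ is rare, and hence $\bar c=c$. The entries of $c$ have their full lengths $\ell_j$, so $\bar g_\nu(x')=c$ implies $g_\nu(x')=c$. Thus $g_\nu=c$ on at least a $2^{-K}$ fraction of $A_0$. ∎

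### 4.5 Forgetting

The rows and columns marked in Section 4.1 were deleted in the first round. By Claim 4.5, every $x\in A_b$ therefore lies in a row piece of $(\nu,c)$. Let $J(x)$ be the core of that piece. Define $J(y)$ for $y\in B_b$ likewise. Every pair in $J(x)$ collides in $x$, and $|J(x)|\le b^{28}$. The same holds for $J(y)$.

Choose $x\in A_b$ and $y\in B_b$ independently and uniformly. The sets $A_b$ and $B_b$ are light and have disjoint cores. So for every pair $e$, at least one of $\Pr[e\in J(x)]$ and $\Pr[e\in J(y)]$ is at most $m^{-1/4}$. By (2),
$$\Pr[J(x)\cap J(y)\ne\emptyset]\le\sum_e\Pr[e\in J(x)]\Pr[e\in J(y)]\le m^{-1/4}\big(\mathbb E|J(x)|+\mathbb E|J(y)|\big)<1 .$$

Hence some row piece and some column piece of $(\nu,c)$ have disjoint cores. They are light, and their product lies in the cell and so in $N_v$. Their densities in $A_0$ and $B_0$ are at least $2^{-\Lambda_i}$. This product is the required position, which proves Lemma 4.2. ∎

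## 5 Consequences for Proof Systems and Protocols

### 5.1 Narrow R(CP)

*Proof of Theorem 1.1.* Combine Proposition 2.1 with Theorem 1.2, taking $m=\sqrt n$. ∎

Since comparisons may use arbitrary functions, the same proof gives somewhat more.

- Inequalities that involve only one player's variables need not count towards the width. All those of one player can be merged into a single comparison.
- Each player may have private extension variables. Computing the bits $[x_i=x_{i'}]$ and $[y_i=y_{i'}]$ by circuits, and forbidding both to be true, gives a 3-CNF formula with the same lower bound.

### 5.2 Protocols with Equality

In the *clique–colouring game*, Alice has a graph on $m^2+1$ vertices with a clique of size $m+1$, and Bob has an $m$-colourable graph on the same vertices. They must find an edge of Alice's graph that is missing from Bob's. A *protocol with equality* is a dag as in Section 2, of constant out-degree, whose sets have the form $\{\alpha(x)=\beta(y)\}$.

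**Corollary 5.1.** *Every protocol with equality for the clique–colouring game has size $m^{\Omega(\log m/\log\log m)}$. So does every dag of out-degree two whose sets are intersections of at most $m^{1/200}$ triangles.*

*Proof.* Take $p=m^2+1$. The pairs that collide in $x$ form a graph with an $(m+1)$-clique. The pairs that do not collide in $y$ form an $m$-colourable graph. So a protocol for the game solves $\mathrm{Coll}^p_m$.

A triangle is one comparison, and an equality is determined by two. Out-degree $\Delta$ can be reduced to two by inserting nodes for unions of children, which multiplies $k$ and the size by at most $\Delta$. Now apply Theorem 1.2. ∎

### 5.3 Lines with Short Real Protocols

*Proof of Theorem 1.3.* Suppose that there are $S\le n^{\log n}$ lines, since otherwise we are done. Give the last line the trivial protocol.

Create a node for each line and each leaf of its protocol at which the line is false. Its set consists of the inputs reaching that leaf. If the line is a clause of the formula, this node is a sink. Otherwise, attach below it a tree that runs the protocols of the premises one after the other, intersecting the set with the outcomes seen so far.

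At a leaf of this tree whose set is nonempty, soundness shows that some premise is false. Add an edge to the node for that premise and the protocol leaf it reached. A leaf whose set is empty is a sink. Discard unreachable nodes.

The result is a $3r$-comparison dag with at most $S2^{3r+1}$ nodes and depth at most $(2r+1)S$. Theorem 1.2 gives
$$(2r+1)S\ge n^{\Omega(\log n/(\log r+\log\log n))},$$
and both assertions follow. ∎

This lets us replace width by rank. The *rank* of an R(CP) line is the dimension of the span of the coefficient vectors of its inequalities.

**Corollary 5.2.** *R(CP) refutations of $\mathrm{BPHP}^{n+1}_n$ whose lines have rank $n^{o(1)}$ contain $n^{\omega(1)}$ inequalities in total, whatever their width and coefficients.*

*Proof.* Meiser [Mei93] showed that for any $H\ge 2$ hyperplanes in $\mathbb R^\rho$, a linear decision tree of depth $(\rho\log H)^{O(1)}$ determines the position of a point relative to all of them.

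Let $a_1,\dots,a_\rho$ be a basis for the coefficient vectors of a line. Apply Meiser's theorem to the point $(a_1z,\dots,a_\rho z)$, where $z$ is the assignment. Each query is an affine function of $z$, so its sign costs two rounds of real communication. In a refutation with polynomially many inequalities, every line therefore has a protocol with $n^{o(1)}$ rounds. This contradicts Theorem 1.3. ∎

## 6 Conclusion

Large coefficients do not allow narrow dag-like R(CP) to refute the bit pigeonhole principle in polynomial size. Several questions remain.

1. Can the restriction on width be removed? Comparison dags with unrestricted $k$ solve every monotone Karchmer–Wigderson game efficiently, so a proof must use more about R(CP) than we do.
2. Do protocols with equality require exponential size? Our recursion loses a multiplicative factor at each level and cannot go beyond $n^{O(\log n)}$.
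3. Is there a lifting theorem from resolution width to comparison dags, as asked in [GGKS20]? Our adversary needs each player to be able to avoid the other's core cheaply, and this does not hold for a general lifted formula.
4. Does Theorem 1.3 hold for lines with short *randomized* protocols?
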